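# Nested Cycles in Subquadratic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A circular proof may pass the result of one recursive call to another. Curzi and Das showed that such nesting takes safe recursion from polynomial time to the elementary functions, by letting values grow. We study what nesting costs when values cannot grow. We prove that every deterministic recursive computation with $b$-bit stack frames and $T$ steps can be simulated in space $O(b+b\log T/\log b)$, in place of the classical $O(b\log T)$.

Consequently every deterministic context-free language is recognisable in space $O(\log^2 n/\log\log n)$. To our knowledge this is the first asymptotic improvement, for these languages, on the 1965 bound of Lewis, Stearns and Hartmanis. It implies $\mathbf{LOGDCFL}\neq\mathbf{DSPACE}(\log^2 n)$. We also show that, on machine words of logarithmic length, safe circular proofs define exactly $\mathbf{LOGDCFL}$, and that without safety they define exactly $\mathbf{NC}$.

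## 1 Introduction

A *circular* proof is a finite graph of inference steps, subject to a global *progressing* condition that guarantees termination. Read as a program, it is a system of mutually recursive equations. Curzi and Das [CD22] brought such proofs into implicit computational complexity by adding a *safety* condition, modelled on the safe recursion of Bellantoni and Cook [BC92]. Their system $\mathsf{CNB}$ defines the elementary functions. A restriction that forbids nested recursive calls defines the polynomial-time functions.

These two systems already differ in growth rate, since nesting produces outputs of exponential length. A harder question remains once growth is excluded: *how much more can general recursion compute than iteration, on data of the same size?* For programs over read-only data, iteration captures logarithmic space and recursion captures $\mathbf P$ [Gur83, Jon99]. Recursive programs that actually run in polynomial time lie in between, and their power is a basic question of implicit complexity [JBKS20].

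The corresponding machine class is $\mathbf{LOGDCFL}$, the languages logspace reducible to a deterministic context-free language [Sud78]. It has been known since 1965 that space $O(\log^2 n)$ suffices for context-free languages [LSH65]. This amounts to keeping $O(\log n)$ stack frames of $O(\log n)$ bits each. Our main result is that deterministic recursion needs asymptotically less:
$$
\mathbf{LOGDCFL}\ \subseteq\ \mathbf{DSPACE}\!\left(\frac{\log^2 n}{\log\log n}\right).
$$

### Circular systems on machine words

We keep the rules and global conditions of [CD22], but interpret them on words of a fixed length, in the spirit of Gurevich's semantics on finite domains [Gur83]. The input is an oracle, and words are long enough to point into it. In this setting, progressing proofs define exactly $\mathbf{NC}$, and safe progressing proofs define exactly $\mathbf{LOGDCFL}$. A circular characterisation of $\mathbf{NC}$ is among the directions proposed in [CD22].

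### Nested recursion in small space

Cook and Mertz [CM24] showed how to evaluate a tree of operations on $b$-bit values while storing only $O(\log b)$ bits per level. Their method does not apply directly to nested recursion, because $h$ levels of nesting can create a chain of $2^h$ dependent values.

We therefore cut the recursion into blocks of $\Theta(\log b)$ levels. Within a block, all chains have length at most $\sqrt b$, so the Cook–Mertz procedure for the entire block fits in $O(b)$ bits. Calls that leave the block are treated as primitive operations and answered by the next block. Thus $\Theta(\log b)$ levels cost as much space as one ordinary stack frame.

### Outline

Section 2 recalls auxiliary pushdown automata and presents them as stack systems. Section 3 defines the circular systems and their semantics on words. Section 4 reduces stack systems to nested recursion of logarithmic height (Lemma 12). Section 5 proves the Compression Lemma (Lemma 14) and the space bounds (Theorem 15 and Corollaries 16 and 17). It does not depend on Section 3. Section 6 characterises the circular systems (Corollary 21). Figure 1 shows how the results fit together.

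$$
\begin{array}{ccccc}
\mathsf{CNB}\text{ on words}&\xrightarrow{\text{Theorem 18}}&\mathbf{LOGDCFL}&&\\[4pt]
&&\big\downarrow{\scriptstyle\ \text{Lemma 12}}&&\\[4pt]
\mathsf{CNB}\text{ on words}&\xleftarrow{\text{Theorem 20}}&\begin{array}{c}\text{nested schemes}\\ \text{of height }O(\log n)\end{array}&\xrightarrow{\text{Lemma 14}}&\mathbf{DSPACE}\!\left(\frac{\log^2n}{\log\log n}\right)
\end{array}
$$

*Figure 1. Each arrow is an inclusion between classes of languages.*

### Comparison with earlier work

S. Cook [Coo79] showed that deterministic context-free languages can be recognised in space $O(\log^2 n)$ and polynomial time simultaneously. The general bound $O(b\log T)$ follows from [Har79, Ruz80].

Bounds of $o(\log^2 n)$ were known for special cases. Mehlhorn [Meh80] obtained $O(\log^2 n/\log\log n)$ for input-driven languages. Allender and Lange [AL98] obtained the same bound for reach-unambiguous logarithmic space, a subclass of $\mathbf{LOGDCFL}$. Tree evaluation was proposed as a problem in $\mathbf{LOGDCFL}$ that might require space $\Omega(\log^2 n)$ [CMW+12], and Cook and Mertz [CM24] placed it in space $O(\log n\log\log n)$. Williams [Wil25] used their procedure to simulate time $t$ in space $O(\sqrt{t\log t})$, and we take from him the idea of treating a whole subcomputation as one gate.

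Two of our lemmas are known in substance. Lemma 12 adapts the parallel simulation of Dymond and Ruzzo [DR00]. Lemma 13 is the procedure of Cook and Mertz (see also [Gol24]). We prove both in the forms we need. Our contributions are the Compression Lemma, the resulting space bounds and the characterisations of the circular systems.

## 2 Preliminaries

We write $|x|$ for the length of the binary notation of $x$, with $|0|=0$. The set $W_b=\{0,\dots,2^b-1\}$ is identified with the set of $b$-bit words. Logarithms are to base 2. When a machine has oracles, queries and answers count towards its space.

### 2.1 Auxiliary pushdown automata

A *deterministic auxiliary pushdown automaton* (DAuxPDA) is a deterministic Turing machine with a read-only input, work tapes and one pushdown store. Only the work tapes count towards its space. By $\mathbf{NC}$ we mean logspace-uniform $\mathbf{NC}$.

**Theorem 1** ([Sud78, Ruz81]). *A language is in $\mathbf{LOGDCFL}$ if and only if some DAuxPDA decides it in space $O(\log n)$ and time $n^{O(1)}$. It is in $\mathbf{NC}$ if and only if some DAuxPDA decides it in space $O(\log n)$ and time $2^{(\log n)^{O(1)}}$.*

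### 2.2 Stack systems

The following abstraction covers both automata and first-order recursive programs.

**Definition 2** (Stack systems). A *stack system of width $d\ge2$* consists of the set of *states* $Q=W_d$, a set $\mathit{Ret}\subseteq Q$, and functions $\mathit{call}:Q\to Q$ and $\mathit{ret}:Q^2\to Q$. A *configuration* is a pair $(\sigma,q)\in Q^*\times Q$, and its *height* is the length of $\sigma$. The steps are:
$$
\begin{aligned}
(\sigma,q)&\to(\sigma q,\ \mathit{call}(q))&&\text{if }q\notin\mathit{Ret},\\
(\sigma p,q)&\to(\sigma,\ \mathit{ret}(p,q))&&\text{if }q\in\mathit{Ret}.
\end{aligned}
$$
The configurations without a successor are those of the form $(\varepsilon,q)$ with $q\in\mathit{Ret}$. We call them *final*.

**Proposition 3.**

1. *If $(\sigma,q)\to^t(\sigma',q')$, then $(\tau\sigma,q)\to^t(\tau\sigma',q')$ by a run that leaves $\tau$ untouched. In particular, if the run from $(\tau\sigma,q)$ is finite, so is the run from $(\sigma,q)$.*
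2. *On a finite run from $(\varepsilon,q)$, every height is at most $2^d$.*

*Proof.* Item 1 is immediate from the form of the steps. For item 2, a stack of greater height contains some state $p$ twice. Consider the part of the run between the moments when these two copies are pushed. It shows that $(\varepsilon,p)\to^+(p\tau,p)$ for some $\tau$. By item 1 this repeats forever, so the run is infinite. ∎

**Proposition 4.** *Let $M$ be a DAuxPDA running in space $s(n)\ge\log n$ and time $T(n)$. For every input $w$ of length $n$, and every $d$ above a fixed multiple of $s(n)$, there are a stack system of width $d$ and a state $q_0$ such that:*

1. *the run from $(\varepsilon,q_0)$ ends after $O(T(n))$ steps, in a state that records whether $M$ accepts $w$;*
2. *$q_0$, $\mathit{Ret}$, $\mathit{call}$ and $\mathit{ret}$ are computable in time $d^{O(1)}$ and space $O(d)$, given $n$, $d$ and random access to $w$.*

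*Proof.* At a constant factor in time, we may normalise $M$ as follows. It keeps the top pushdown symbol in its finite control. Each non-halting control state either pushes one symbol without inspecting the store, or pops one symbol. Other moves are replaced by a dummy push and pop. Finally, using a bottom marker, $M$ starts and halts with an empty store.

A state of the stack system codes a control state, the head positions and the work tapes. Let $\mathit{Ret}$ consist of the states that pop or halt. Let $\mathit{call}(q)$ be the successor of a pushing state $q$. Let $\mathit{ret}(p,q)$ be the successor of $q$ when it pops the symbol that $p$ pushes. All values not specified by this description are set to $0$. ∎

## 3 Circular systems on machine words

### 3.1 Coderivations and global conditions

We recall the systems of [CD22] through the equations that interpret their rules.

**Definition 5** (Regular coderivations). A *regular coderivation* over an oracle $a$ is given by a finite rooted directed graph in which all nodes are reachable from the root. Each node carries a function symbol $f(\vec x;\vec y)$, with *normal* arguments $\vec x$, *safe* arguments $\vec y$, and a normal or safe output. It also carries one of the rules below, where $g,h,h_0,h_1$ are the symbols at its premises and $i\in\{0,1\}$.

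- Initial rules: $f(;y)=y$, or $f(;)=0$, or $f(;y)=a(y)$.
- Successors: $f(\vec x;\vec y)=\mathsf s_i(g(\vec x;\vec y))$.
- Weakening and exchange: $f$ calls $g$ after deleting one argument, or after swapping two adjacent arguments of the same sort.
- $\Box_l$: $f(x,\vec x;\vec y)=g(\vec x;\vec y,x)$.
- $\Box_r$: $f(\vec x;)=g(\vec x;)$, where $g$ has safe output and $f$ has normal output.
- $\mathsf{cut}_N$: $f(\vec x;\vec y)=h(\vec x;\vec y,g(\vec x;\vec y))$, where $g$ has safe output.
- $\mathsf{cut}_\Box$: $f(\vec x;\vec y)=h(g(\vec x;\vec y),\vec x;\vec y)$, where $g$ has normal output.
- $\mathsf{cond}_N$: $f(\vec x;\vec y,0)=g(\vec x;\vec y)$, and $f(\vec x;\vec y,2y+i)=h_i(\vec x;\vec y,y)$ if $2y+i\ne0$.
- $\mathsf{cond}_\Box$: $f(0,\vec x;\vec y)=g(\vec x;\vec y)$, and $f(2x+i,\vec x;\vec y)=h_i(x,\vec x;\vec y)$ if $2x+i\ne0$.

Initial rules, conditionals and the premises of conditionals have safe outputs. Except for $\Box_r$, the other rules inherit the output sort of their last premise. We write $f_{\mathcal D}$ for the symbol at the root of $\mathcal D$.

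**Definition 6** (Progress and safety). A *branch* is a path from the root. A *thread* along a branch starts at a normal argument of one of its nodes. It follows that argument from conclusions to premises for as long as it is passed on as a normal argument, unchanged or halved.

A coderivation is *progressing* if every infinite branch has a thread that is halved by $\mathsf{cond}_\Box$ infinitely often. It is *safe* if every infinite branch meets $\mathsf{cut}_\Box$ only finitely often. The system $\mathsf{CNB}$ consists of the safe progressing regular coderivations.

### 3.2 Semantics on words

**Definition 7** (Word semantics). Let $b\ge1$, and let $a$ take values in $\{0,1\}$. The semantics *on $b$-bit words* evaluates the equations of Definition 5 by value, with arguments in $W_b$ and with $\mathsf s_i(x)=(2x+i)\bmod 2^b$.

**Example 8** (A nested cycle). If $g$ and $h$ are given by $\mathsf{CNB}$-coderivations, then so is
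$$
f(0;y)=g(;y),\qquad f(2x+i;y)=h\big(;y,\ f(x;f(x;y))\big)\quad(2x+i\neq0).
$$
One uses a $\mathsf{cond}_\Box$ step followed by two $\mathsf{cut}_N$ steps whose left premises lead back to the root. Ordinary evaluation retains $y$ during both recursive calls. When $|x|=b$, its stack therefore reaches $\Theta(b^2)$ bits.

On words, the two global conditions bound the depth of recursion.

**Proposition 9.** *Fix a progressing regular coderivation $\mathcal D$. On $b$-bit words, every chain of calls has length $b^{O(1)}$. If $\mathcal D$ is also safe, every chain has length $O(b)$.*

*Proof.* A chain of calls follows a path in the graph. Label each call by its node and the lengths of its normal arguments. There are $b^{O(1)}$ possible labels.

Suppose that a label occurs twice. Repeating the closed walk between the two occurrences gives an infinite branch, along which the labels can be repeated periodically. Along any thread these lengths never increase, and they decrease at each halving. No thread is therefore halved infinitely often, contradicting progress. This proves the first bound.

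Now let $\mathcal D$ be safe, with $m$ nodes. No $\mathsf{cut}_\Box$ node lies on a cycle, so a chain contains at most $m$ such steps. Between them, the sum of $|x|+1$ over the normal arguments $x$ is $O(b)$ and never increases. It decreases at each $\mathsf{cond}_\Box$ step. By progress every cycle contains such a step, so one occurs among any $m$ consecutive steps. The second bound follows. ∎

**Definition 10** (Definable languages). For $w=w_0\cdots w_{n-1}\in\{0,1\}^*$, put $z=n+2$, so that $|z|\ge2$. Let $a_w(i)=w_i$ for $i<n$, and $a_w(i)=0$ otherwise. A progressing regular coderivation $\mathcal D$ *defines $L$ on words* if there is a constant $c\ge1$ such that, for all $w$,
$$
w\in L\iff f_{\mathcal D}(z;)\ne0\quad\text{on $c|z|$-bit words with oracle }a_w.
$$

## 4 Nested recursion schemes

This section reduces arbitrary stack systems to recursion of the shape seen in Example 8.

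### 4.1 Straight-line programs with recursive calls

**Definition 11** (Nested schemes). A *straight-line program* of length $L$ has an input $v_0$, instructions
$$
v_i=g_i(v_{p_i},v_{q_i})\qquad(1\le i\le L,\ \ p_i,q_i<i),
$$
and output $v_L$. A *nested scheme* $\Phi$ is a straight-line program in which some instructions are instead *calls* $v_i=f(v_{p_i})$ to a function variable $f$.

An *interpretation* of $\Phi$ on $W_b$ supplies a total *basic function* $g_i:W_b^2\to W_b$ for each instruction that is not a call, and a total function $f_0:W_b\to W_b$. It determines total functions $f_{h+1}=\Phi(f_h)$, where $\Phi(f_h)$ is computed by $\Phi$ with $f_h$ answering the calls. We call $h$ the *height*.

### 4.2 The Balancing Lemma

**Lemma 12** (Balancing Lemma, after [DR00]). *There are a nested scheme $\Phi$ and a constant $C$ with the following property. Every stack system of width $d$ determines an interpretation of $\Phi$ on $W_{Cd}$ such that, whenever the run from $(\varepsilon,q)$ is finite, with $T$ steps:*

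1. *for every $h$, the function $f_h$ maps a code of $q$ to a code of the height and state of some configuration on that run;*
2. *if $2^h>T$, that configuration is final.*

*The codings, the basic functions and $f_0$ are computable in time $d^{O(1)}$ and space $O(d)$, with oracle access to the stack system.*

The proof doubles the number of simulated steps at each level. A stack is too long to pass as an argument, so we name it by a state from which it was built. A second function describes how later computation consumes such a stack.

*Proof.* Write $\sigma{\restriction}j$ for the bottom $j$ entries of $\sigma$. For configurations $c,c'$, write $c\searrow_m c'$ if there is a $t$ such that $c\to^t c'$ and no configuration reached from $c$ in at most $\max(t,m)$ steps is lower than $c'$.

Call a state $u$ *good* if the run from $(\varepsilon,u)$ is finite. By induction on $k$ we define, for good $u$, a stack $\sigma_k(u)$ and a pair $\mathsf{Run}_k(u)$. Call $(u,j,x)$ *$k$-good* if $u$ is good, $j$ is at most the height of $\sigma_k(u)$, and the run from $(\sigma_k(u){\restriction}j,x)$ is finite. For such triples we also define a pair $\mathsf{Pop}_k(u,j,x)$. We maintain two invariants.

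- **(R$_k$)** If $\mathsf{Run}_k(u)=(n,v)$, then $\sigma_k(u)$ has height $n$, and $(\varepsilon,u)\to^t(\sigma_k(u),v)$ for some $t$. Either $t\ge2^k$ or the latter configuration is final.
- **(P$_k$)** If $\mathsf{Pop}_k(u,j,x)=(j',x')$, then $j'\le j$ and $(\sigma_k(u){\restriction}j,x)\searrow_{2^k}(\sigma_k(u){\restriction}j',x')$.

Every call made below concerns a configuration on a finite run, possibly with a bottom part of its stack deleted. By Proposition 3(1), all such calls have good arguments.

*Base case.* If $u\in\mathit{Ret}$, put $\sigma_0(u)=\varepsilon$ and $\mathsf{Run}_0(u)=(0,u)$. Otherwise put $\sigma_0(u)=u$ and $\mathsf{Run}_0(u)=(1,\mathit{call}(u))$. Put
$$
\mathsf{Pop}_0(u,j,x)=
\begin{cases}
(0,\mathit{ret}(u,x))&\text{if }j=1\text{ and }x\in\mathit{Ret},\\
(j,x)&\text{otherwise.}
\end{cases}
$$
Both invariants hold by inspection of a single step.

*Definition of $\mathsf{Run}_{k+1}$.* Compute
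$$
(n,v)=\mathsf{Run}_k(u),\qquad(i,w)=\mathsf{Pop}_k(u,n,v),\qquad(n',v')=\mathsf{Run}_k(w),\tag{1}
$$
and put
$$
\sigma_{k+1}(u)=(\sigma_k(u){\restriction}i)\,\sigma_k(w),\qquad\mathsf{Run}_{k+1}(u)=(i+n',v').
$$
By Proposition 3(1), the three calls describe consecutive parts of the run from $(\varepsilon,u)$, ending in $(\sigma_{k+1}(u),v')$. Suppose that this configuration is not final. Then the first part has at least $2^k$ steps. If the third part does too, (R$_{k+1}$) holds. Otherwise $n'=0$ and $v'\in\mathit{Ret}$, and hence $i>0$. The next step then goes below height $i$. By (P$_k$), the second and third parts together have at least $2^k$ steps. This proves (R$_{k+1}$).

*Doubling the margin.* For $k$-good $(u,j,x)$, compute
$$
(j_1,x_1)=\mathsf{Pop}_k(u,j,x),\qquad(m,x_2)=\mathsf{Run}_{k+1}(x_1),
$$
and put
$$
\mathsf{Pop}^+_k(u,j,x)=
\begin{cases}
\mathsf{Pop}_k(u,j_1,x_2)&\text{if }m=0\text{ and }x_2\in\mathit{Ret},\\
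(j_1,x_1)&\text{otherwise.}
\end{cases}
$$
We claim that $\mathsf{Pop}^+_k$ satisfies (P$_k$) with $2^{k+1}$ in place of $2^k$. Write $\sigma=\sigma_k(u)$. The run from $(\sigma{\restriction}j,x)$ reaches $(\sigma{\restriction}j_1,x_1)$ without going below height $j_1$.

In the second case of the definition, the run stays at height at least $j_1$ for a further $2^{k+1}$ steps, by (R$_{k+1}$). This gives the claim.

In the first case, the run continues to $(\sigma{\restriction}j_1,x_2)$ without going below $j_1$. If $j_1=0$, the claim is immediate. If $j_1>0$, the next step goes below $j_1$, so at least $2^k$ steps have already passed. The last call to $\mathsf{Pop}_k$ returns a height at most $j_1$ and accounts for a further $2^k$ steps. This again gives the claim.

*Definition of $\mathsf{Pop}_{k+1}$.* Let $(u,j,x)$ be $(k+1)$-good, and compute $i$ and $w$ as in (1).

- If $j\le i$, return $\mathsf{Pop}_k^+(u,j,x)$.
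- If $j>i$, compute $(j',x')=\mathsf{Pop}_k^+(w,j-i,x)$. Return $(i+j',x')$ if $j'>0$, and return $\mathsf{Pop}_k^+(u,i,x')$ if $j'=0$.

When $j\le i$, invariant (P$_{k+1}$) is the claim just proved. When $j>i$ and $j'>0$, the upper part of the stack stays nonempty throughout the period covered by the claim. The claim therefore transfers to the whole stack by Proposition 3(1). When $j'=0$, the run reaches $(\sigma_k(u){\restriction}i,x')$ without going below height $i$, and the claim applies from there. Thus (P$_{k+1}$) holds.

*The scheme.* Regard $\mathsf{Run}_k$ and $\mathsf{Pop}_k$ as one function from tagged questions to answers. A question at level $k+1$ is answered using at most $2+5+5=12$ adaptive questions at level $k$, by a procedure that does not depend on $k$. By Proposition 3(2), all heights in good questions and their answers are at most $2^d$. Hence each question or answer fits in $5d$ bits.

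Take $C=65$, so that one word can hold a record of a question and twelve answers. The scheme $\Phi$ repeats three instructions twelve times: compute the next question from the record, call $f$ on it, and add the answer to the record. A last instruction computes the result. If fewer questions are needed, dummy questions are asked and their answers ignored. Let $f_0$ implement the base case. All these functions return $0$ on malformed data or overflow, so they are total, and they meet the stated resource bounds.

By induction, $f_k$ answers every good question of level $k$ correctly. Items 1 and 2 now follow from (R$_h$). ∎

## 5 Space bounds for nested recursion

### 5.1 Evaluating short straight-line programs

Storing every value of a straight-line program takes $Lb$ bits. The next lemma uses a constant number of words, together with a few bits per instruction.

**Lemma 13** (Cook and Mertz [CM24]). *Given a straight-line program of length $L$, an input in $W_b$ with $b\ge2$, and oracle access to total functions $g_i:W_b^2\to W_b$, the output can be computed in space $O(b+L\log(bL))$.*

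*Proof.* Let $s=\lceil\log b\rceil$ and $m=\lceil b/s\rceil$. Choose a prime $p$ with $2m2^s<p\le4m2^s$, and regard $H=\{0,\dots,2^s-1\}$ as a subset of $\mathbb F_p$. Identify each word with its vector of $m$ digits in base $2^s$. Since $p=O(b^2)$, a vector in $\mathbb F_p^m$ occupies $O(b)$ bits.

For $u\in W_b$ and each instruction $i$, define
$$
\delta_u(X)=\prod_{t=1}^m\ \prod_{\eta\in H\setminus\{u_t\}}\frac{X_t-\eta}{u_t-\eta},
\qquad
P_i(X,Y)=\sum_{u,u'\in W_b}\delta_u(X)\,\delta_{u'}(Y)\,g_i(u,u').
$$
The vector of polynomials $P_i$ agrees with $g_i$ on words. Its degree is at most $2m(2^s-1)<p-1$. It can be evaluated at any point in space $O(b)$, by enumerating $u,u'$ and querying the oracle.

The sum $\sum_{\lambda\in\mathbb F_p^*}\lambda^e$ equals $-1$ for $e=0$, and equals $0$ for $0<e<p-1$. Expanding in powers of $\lambda$ therefore gives, for all vectors $\tau,\tau',v,v'$,
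$$
\sum_{\lambda\in\mathbb F_p^*}P_i(\lambda\tau+v,\ \lambda\tau'+v')=-P_i(v,v').\tag{2}
$$

We use three registers holding vectors in $\mathbb F_p^m$. For a register $R$ and a sign $\kappa=\pm1$, the procedure $\mathsf{Add}(i,R,\kappa)$ will add $\kappa v_i$ to $R$ and restore the other two registers, whatever their initial contents. For $i=0$ it reads the input. For $i>0$, let $R',R''$ be the other two registers. For each $\lambda\in\mathbb F_p^*$ it does the following:

1. Multiply $R'$ and $R''$ by $\lambda$.
2. Run $\mathsf{Add}(p_i,R',1)$ and $\mathsf{Add}(q_i,R'',1)$.
3. Subtract $\kappa P_i(R',R'')$ from $R$.
4. Run $\mathsf{Add}(p_i,R',-1)$ and $\mathsf{Add}(q_i,R'',-1)$.
5. Divide $R'$ and $R''$ by $\lambda$.

By induction on $i$, each round restores $R'$ and $R''$. By (2), the total change to $R$ is $\kappa P_i(v_{p_i},v_{q_i})=\kappa v_i$. Running $\mathsf{Add}(L,R,1)$ on zeroed registers thus computes the output.

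The recursion has depth at most $L+1$. Each level stores $i$, $\lambda$ and $O(1)$ further bits. The registers and the workspace for step 3 are shared by all levels. This gives the stated bound. ∎

### 5.2 The Compression Lemma

**Lemma 14** (Compression Lemma). *Fix a nested scheme $\Phi$. Given $b\ge2$, a height $h$, a word $x\in W_b$ and oracle access to an interpretation on $W_b$, the value $f_h(x)$ can be computed in space*
$$
O\!\left(b+\frac{hb}{\log b}\right).
$$

The procedure of Lemma 13 queries its gates on every word, including words that never arise in the intended computation. This is why Definition 11 requires total functions. Since each $f_j$ is total, it can itself serve as a gate.

*Proof.* Let $r\ge2$ bound the length of $\Phi$. Put $\Phi^1=\Phi$, and obtain $\Phi^{t+1}$ by replacing each call in $\Phi^t$ with a copy of $\Phi$. Then $\Phi^t$ has length at most $r^t$, and
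$$
f_{j+t}=\Phi^t(f_j)\qquad\text{for all }j.\tag{3}
$$
Choose
$$
k=\max\left(1,\left\lfloor\frac{\log b}{2\log r}\right\rfloor\right).
$$
Then $k=\Theta(\log b)$. For $t\le k$, the program $\Phi^t$ has length $L\le\max(r,\sqrt b)$, so it can be written down in space $O(b)$.

We define a procedure $\mathsf{Eval}(j,y)$ that returns $f_j(y)$ for every $y\in W_b$. If $j=0$, it queries the oracle. Otherwise it sets $t=\min(k,j)$ and evaluates $\Phi^t$ on $y$ by Lemma 13. A query to a basic function goes to the oracle. A call instruction is treated as the gate $(u,u')\mapsto f_{j-t}(u)$. Each query to this gate is answered by running $\mathsf{Eval}(j-t,u)$ in fresh workspace, which is released afterwards. Correctness follows from (3) by induction on $j$.

Apart from its recursive invocations, one invocation of $\mathsf{Eval}$ stores $y$, $t$, the program $\Phi^t$ and the workspace of Lemma 13. Together these occupy
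$$
O\big(b+L\log(bL)\big)=O(b)
$$
bits. The index $j$ is kept in one global counter of $O(\log(h+2))$ bits. At most $\lceil h/k\rceil+1$ invocations are active at once. The total space is therefore $O(b+hb/\log b)$. ∎

### 5.3 Main results

**Theorem 15.** *There is an algorithm that, given oracle access to a stack system of width $d$ and a state $q$ whose run from $(\varepsilon,q)$ ends after $T\ge1$ steps, computes the final state in space*
$$
O\!\left(d+\frac{d\log T}{\log d}\right).
$$
*The algorithm need not know $T$.*

*Proof.* Take the scheme and interpretation of Lemma 12. For $h=0,1,2,\dots$, use Lemma 14 to evaluate $f_h$ on the code of $q$. Stop when the answer has height $0$ and a state in $\mathit{Ret}$. By Lemma 12(1), this is the final state. By Lemma 12(2), the search stops with $h\le\lfloor\log T\rfloor+1$. Answering queries to the interpretation takes a further $O(d)$ bits. ∎

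**Corollary 16.** *Let $s(n)\ge\log n$ be space constructible. A language decided by a DAuxPDA in space $s$ and time $T$ lies in $\mathbf{DSPACE}(s+s\log T/\log s)$. In particular,*
$$
\mathbf{LOGDCFL}\subseteq\mathbf{DSPACE}(\log^2n/\log\log n),
$$
*and every deterministic context-free language is recognisable in this space.*

*Proof.* Apply Theorem 15 to the stack system of Proposition 4, with $d=O(s(n))$. Its oracle queries can be answered from the input tape in space $O(d)$. The second statement follows by Theorem 1. ∎

**Corollary 17.** *Some language in $\mathbf{DSPACE}(\log^2n)$ is not decided by any DAuxPDA in space $O(\log n)$ and time $n^{o(\log\log n)}$. In particular, $\mathbf{LOGDCFL}\subsetneq\mathbf{DSPACE}(\log^2n)$.*

*Proof.* By Corollary 16, any such automaton can be simulated in space $o(\log^2n)$. The space hierarchy theorem [SHL65] provides a language in $\mathbf{DSPACE}(\log^2n)$ that cannot be decided in space $o(\log^2n)$. ∎

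## 6 Characterisations for circular systems

We now show that these bounds apply to circular proofs, and that safe circular proofs on words are as expressive as logspace, polynomial-time DAuxPDAs.

### 6.1 Soundness

**Theorem 18.** *A language defined on words by a progressing regular coderivation $\mathcal D$ is in $\mathbf{NC}$. If $\mathcal D\in\mathsf{CNB}$, the language is in $\mathbf{LOGDCFL}$. Moreover, for every $\mathcal D\in\mathsf{CNB}$, the function $f_{\mathcal D}$ on $b$-bit words is computable from its oracle in space $O(b^2/\log b)$.*

*Proof.* Evaluation is described by a stack system of width $O(b)$. Its states in $\mathit{Ret}$ are values. Every other state consists of a node, its arguments and the results of its completed calls, with at least one call still pending.

The function $\mathit{call}$ starts the next pending call, giving its value immediately if its rule is initial. The function $\mathit{ret}$ records a result. If no call is then pending, it gives the value of the node instead.

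Each rule makes at most two calls. By Proposition 9, the run therefore has $2^{b^{O(1)}}$ steps, and $2^{O(b)}$ steps if $\mathcal D$ is safe. Theorem 15 gives the space bound. For $b=O(\log n)$, a DAuxPDA can execute the system with the current state on its work tape. Theorem 1 then gives the two inclusions. ∎

### 6.2 Completeness

We use the notation of Definition 10. Call a family of functions $g_w(\vec y)$, on arguments of length at most a fixed multiple of $|z|$, *feasible* if a single machine computes it from $z$, $\vec y$ and the oracle $a_w$ in time $|z|^{O(1)}$ and space $O(|z|)$. The output counts towards this space.

**Lemma 19.** *For every feasible family $g_w$ there is a $\mathsf{CNB}$-coderivation $\mathcal D$ such that, for all sufficiently large constants $c$ and all $w$, we have $f_{\mathcal D}(z;\vec y)=g_w(\vec y)$ on $c|z|$-bit words.*

*Proof.* Represent each tape by two binary stacks, and each stack by a number with a leading sentinel bit. This gives a register machine for $g_w$ with polynomial running time, whose registers have length $O(|z|)$. Its instructions are zero, copy, $\mathsf s_0$, $\mathsf s_1$, halving, oracle queries, and tests for zero and parity. Keep the control state in one more register, and let halting configurations be stationary.

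For large $c$ no register overflows. One machine step is then a tuple $\vec G(z;\vec r)$ of functions given by acyclic coderivations.

Whenever the components of a tuple $\vec G$ are given by $\mathsf{CNB}$-coderivations, so are the functions
$$
I_j(0,z;\vec r)=r_j,\qquad I_j(2x+i,z;\vec r)=I_j\big(x,z;\vec G(z;\vec r)\big)\quad(2x+i\ne0).
$$
To see this, start with $\mathsf{cond}_\Box$. Compute the new registers by $\mathsf{cut}_N$ steps, delete the old ones, and return to the root. A branch that returns infinitely often halves the thread of $x$ infinitely often and meets no $\mathsf{cut}_\Box$. Any other infinite branch eventually stays in a coderivation for a component of $\vec G$.

One $\mathsf{cut}_\Box$ outside the cycle sets the first argument to $z$, giving the $|z|$-fold iterate of $\vec G$. Repeating the construction $t$ times gives the $|z|^t$-fold iterate. Since $|z|\ge2$, this covers the running time for a suitable constant $t$. Finitely many further steps initialise the registers and select the output. ∎

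**Theorem 20.** *Every language in $\mathbf{LOGDCFL}$ is defined on words by a $\mathsf{CNB}$-coderivation. Every language in $\mathbf{NC}$ is defined on words by a progressing regular coderivation.*

*Proof.* Apply Theorem 1, Proposition 4 and Lemma 12, taking $d$ to be a fixed multiple of $|z|$. Let $T$ bound the length of the run from the initial state. The resulting basic functions and $f_0$ are feasible. So are the code of the initial state and the test for acceptance. By Lemma 19, all are definable in $\mathsf{CNB}$ with a common constant $c$. It remains to define $f_h$ for some $h>\log T$.

For $\mathbf{LOGDCFL}$, define
$$
F(0,z;y)=f_0(y),\qquad F(2x+i,z;y)=\Phi\big(\lambda v.\,F(x,z;v)\big)(y)\quad(2x+i\ne0).
$$
The coderivation starts with $\mathsf{cond}_\Box$ and has one $\mathsf{cut}_N$ for each instruction of $\Phi$. After weakenings and exchanges, the left premise of that cut leads either to the coderivation for a basic function or back to the root. The last right premise is a projection. This coderivation is safe and progressing by the same analysis of branches as in Lemma 19.

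By induction, $F(x,z;y)=f_{|x|}(y)$. Choose a constant $e$ with $e|z|>\log T$. The number $2^{e|z|}-1$ is a feasible function of $z$ alone. After enlarging $c$ if necessary, we substitute it for $x$ using $\Box_r$ and one $\mathsf{cut}_\Box$ outside all cycles.

For $\mathbf{NC}$, replace $x$ by normal arguments $x_1,\dots,x_k$, all initially equal to $z$. Test $x_k,x_{k-1},\dots$ in turn by $\mathsf{cond}_\Box$, stopping at the first nonzero argument $x_i$, which is thereby halved. Reset $x_{i+1},\dots,x_k$ to $z$ by $\mathsf{cut}_\Box$ steps, and execute $\Phi$ with recursive calls at the new tuple. If all arguments are zero, use $f_0$.

Each round decreases $\sum_j|x_j|(|z|+1)^{k-j}$ by exactly one. Hence this defines $f_h$ for $h=(|z|+1)^k-1$, which exceeds $\log T$ for a suitable constant $k$.

To check progress, consider a branch with infinitely many rounds. Let $i$ be the least index whose argument is halved infinitely often. From some point on, every round either halves $x_i$ or leaves it untouched, so its thread is halved infinitely often. All other infinite branches eventually stay in a coderivation supplied by Lemma 19. ∎

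Combining Theorems 18 and 20 with Corollary 16 gives the characterisations.

**Corollary 21.** *On words:*

1. *the progressing regular coderivations define exactly the languages in $\mathbf{NC}$;*
2. *the $\mathsf{CNB}$-coderivations define exactly the languages in $\mathbf{LOGDCFL}$, all of which lie in $\mathbf{DSPACE}(\log^2n/\log\log n)$.*

## 7 Conclusions and further remarks

On data of fixed size, safe nested cycles have the power of deterministic pushdown computation in polynomial time. Both can be evaluated in less space than a balanced call stack occupies. Theorem 15 does not depend on a particular syntax. For example, it also places the polynomial-time first-order cons-free programs of [JBKS20], whose frames have $O(\log n)$ bits, in space $O(\log^2n/\log\log n)$.

### 7.1 On the size of the saving

We do not decide whether $\mathbf{LOGDCFL}$ equals logarithmic space. The saving in Lemma 14 is the logarithm of the length of the straight-line programs that we can evaluate in space $O(b)$. A larger saving by the same route would require handling unfoldings of length superpolynomial in $b$.

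### 7.2 On running time

Each block evaluates the next on all words, so our simulation of $\mathbf{LOGDCFL}$ takes superpolynomial time. We leave open whether space $o(\log^2n)$ can be achieved together with polynomial time, which would strengthen [Coo79].

### 7.3 Towards nondeterministic recursion

Determinism is used in the Balancing Lemma, where each question leads to only a constant number of questions at the level below. The usual recursions for $\mathbf{NL}$ and for arbitrary context-free languages search through polynomially many. Our argument therefore gives no improvement for those classes.
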